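\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathbb O_p}
\newcommand{\kk}{\Bbbk}
\newcommand{\U}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\sD}{\mathsf D}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
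\newcommand{\f}{\mathbf f}
\newcommand{\bu}{\mathbf u}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\uH}{\underline H}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\RG}{R\Gamma}
\newcommand{\qbinom}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}

\title[$p$-DG Kac-Moody $2$-categories]{\boldmath On the Grothendieck ring
of the $p$-DG Kac-Moody $2$-category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\it Mathematics Subject Classification}: 17B37, 18N25.}

\begin{abstract}
We show that finite cell modules over the $p$-DG Kac-Moody $2$-category
categorify the small quantum group at a prime root of unity for every
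simply-laced Cartan matrix, whether or not it is of finite type.
\end{abstract}

\maketitle

\section{Introduction}

The input for this paper consists of:
\begin{itemize}
\item a finite quiver without loops, having vertex set $I$ and $m_{ij}$
arrows from $i$ to $j$ for $i\ne j$;
\item an algebraically closed field $\kk$ of characteristic $p$, where
$p>m_{ij}+m_{ji}$ for all $i\neq j$.
\end{itemize}
Every prime is allowed if there are no multiple edges. Put $m_{ii}:=-1$ and
$i\cdot j:=-m_{ij}-m_{ji}$. Thus $(i\cdot j)$ is an arbitrary symmetric
generalized Cartan matrix.

For $\nu=\sum\nu_ii\in\N[I]$ of height $|\nu|=n$, let
$\Pol(\nu):=\bigoplus_\bi\kk[x_1,\dots,x_n]e(\bi)$, summing over the words
$\bi$ of weight $\nu$. The {\em quiver Hecke algebra} $R(\nu)$ of
\cite{KL1,KL2,R1} is the algebra of operators on $\Pol(\nu)$ generated by the
projections $e(\bi)$, the $x_k$, and
$$
\tau_k:fe(\bi)\mapsto
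\begin{cases}
(x_{k+1}-x_k)^{m_{i_ki_{k+1}}}s_k(f)\,e(s_k\bi)&\text{if $i_k\ne i_{k+1}$,}\\
(x_k-x_{k+1})^{-1}(f-s_kf)\,e(\bi)&\text{if $i_k=i_{k+1}$.}
\end{cases}
$$
Let $\U$ be the Kac-Moody $2$-category with the corresponding parameters.
We use Rouquier's presentation \cite{R1}, which Brundan \cite{B} proved to be
equivalent to that of Khovanov and Lauda \cite{KL3}. The objects are the
weights $\la$; we write $\la_i:=\langle h_i,\la\rangle$. The generating
$1$-morphisms are $E_i1_\la$ and $F_i1_\la$. The generating $2$-morphisms are
$$
x:E_i\to E_i,\quad \tau:E_iE_j\to E_jE_i,\quad
\eta:1_\la\to F_iE_i1_\la,\quad \eps:E_iF_i1_\la\to1_\la,
$$
of degrees $2$, $-i\cdot j$, $1+\la_i$ and $1-\la_i$. One requires that $x$
and $\tau$ satisfy the relations of the algebras $R(\nu)$, that $\eta$ and
$\eps$ are the unit and counit of an adjunction, and that the $2$-morphisms
(\ref{inv1})--(\ref{inv3}) below are invertible.

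\begin{definition}
Let $\partial$ be the derivation of $\U$, and of each $R(\nu)$, given by
\begin{equation}\label{dif}
\partial x=x^2,\quad
\partial\tau=\delta_{ij}-(i\cdot j)\,\tau x_1,\quad
\partial\eta=(1+\la_i)\,x\eta,\quad
\partial\eps=(1-\la_i)\,\eps x.
\end{equation}
Here $x_1$ is the dot on the left hand strand, and in the last two formulae
the dot is on $E_i$. We will see that $\partial$ is well defined with
$\partial^p=0$.
\end{definition}

So $R(\nu)$ and $\U$ are $p$-DG algebras and categories in the sense of
\cite{K,Q}. On $R(\nu)$ this is, in simply-laced type, the differential
$\partial_{-1}$ of Khovanov and Qi \cite{KQ}; it is conjugate to their
$\partial_1$. Let $\cF(R(\nu))$ be the category of {\em finite cell modules},
i.e. the triangulated subcategory of the $p$-DG derived category generated by
the grading shifts of the modules $R(\nu)e(\bi)$. Define $\cF(\U)$ likewise
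from the representable modules over the morphism categories of $\U$. Closing
up under direct summands gives the compact derived categories $D^c(R(\nu))$
and $D^c(\U)$. All of their Grothendieck groups are modules over
$$
\OO:=\Z[q,q^{-1}]/(\Psi),\qquad \Psi:=1+q^2+\cdots+q^{2p-2}.
$$

Let $\f$ and $\dot{\mathbf U}$ be Lusztig's $\Z[q,q^{-1}]$-forms of the
positive half and the modified form of the quantum group \cite{L}. The
{\em small quantum groups} are the subalgebra $\bu^+\subseteq\OO\otimes\f$
generated by the $\theta_i$, and the subalgebra
$\dot\bu\subseteq\OO\otimes\dot{\mathbf U}$ generated by the $1_\la$,
$E_i1_\la$ and $F_i1_\la$.

\vspace{2mm}
\noindent
{\bf Main Theorem.}
{\em For every symmetric Cartan matrix there are $\OO$-algebra isomorphisms
$$
\bu^+\cong\bigoplus_{\nu}K_0(\cF(R(\nu))),\qquad
\dot\bu\cong K_0(\cF(\U)),
$$
which send the generators to the classes of the corresponding modules.}
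\vspace{2mm}

The motivation is the proposal of Crane and Frenkel \cite{CF} to categorify
quantum groups at roots of unity. Khovanov and Qi
\cite[Conjecture 4.18]{KQ} conjectured that
$\bigoplus_\nu K_0(D^c(R(\nu)))\cong\bu^+$ for a simply-laced graph. They
proved this for $\mathfrak{sl}_2$, and they categorified the Serre relations
in general. Stephens \cite{S} settled the case of $\mathfrak{sl}_3$. Elias and
Qi \cite{EQ1,EQ2} treated the whole of quantum $\mathfrak{sl}_2$. These
arguments rest on explicit idempotent decompositions which are compatible with
$\partial$. Such decompositions cannot be expected in general; see \cite{EQ3}
for the analogous obstruction in the Hecke category. In infinite type there
are further difficulties: $R(\nu)$ need not have finite global dimension, and
we know of no presentation of $\bu^+$.

By Thomason's theorem \cite{T}, $K_0(\cF)$ embeds into $K_0(D^c)$, with
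equality if and only if $\cF=D^c$. So the Main Theorem shows in all types that
$\bu^+$ and $\dot\bu$ are precisely the subalgebras of $K_0(D^c)$ generated by
the Chevalley generators. What remains of the Khovanov-Qi conjecture is the
assertion that $\cF(R(\nu))$ is closed under direct summands. We prove this
under a condition involving only the weights in the fundamental chamber. Let
$a_{\max}:=\max_{i,j}|i\cdot j|$.

\begin{theorem}\label{summands}
Let $\nu\in\N[I]$. Suppose that $p\ge a_{\max}|\mu|^4$ for every
$0\ne\mu\le\nu$ such that $i\cdot\mu\le0$ for all $i\in I$. Then
$\cF(R(\nu))=D^c(R(\nu))$, hence $K_0(D^c(R(\nu)))\cong\bu^+_\nu$.
\end{theorem}

Thus, for any graph, the conjecture holds in each weight for all but finitely
many $p$. In affine type the condition concerns only multiples of the null
root, and in finite type it is empty. We do not know whether it can be dropped
in general, and we make no claim about summands in $\cF(\U)$.

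Here is the strategy. The vector field $x^2\frac{d}{dx}$ extends to $\PP^1$,
and we extend $R(\nu)$ accordingly to an $SL_2$-equivariant sheaf of algebras
on a product of symmetric powers of $\PP^1$. The sheaves which extend the
modules $R(\nu)e(\bi)$ are constant in their first variable. We show that
sheaves with this property are torsion-free, so that they form an abelian
category of finite length. Composition series in this category take the place
of idempotent decompositions. They give a categorification of $\f$ at generic
$q$ in which everything commutes with $\partial$ (Theorem~\ref{generic}). The
Main Theorem is obtained from it by restricting to the affine line.

The induction in Theorem~\ref{heart} is modeled on Lusztig's treatment of
simple perverse sheaves \cite[Chapters 9--10]{L}. Elias and Qi \cite{EQ4}
studied the action of $\mathfrak{sl}_2$ on quiver Hecke algebras and drew
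attention to its finite-dimensional part; our global sections are a geometric
version of that. Grlj and Lauda \cite{GL} extended the action to the Witt
algebra and to $\U$ in simply-laced type. Building Hecke algebras as sheaves of
operators goes back to \cite{GKV}. A different family of quiver Hecke algebras
attached to curves is studied in \cite{MM}.

\section{Sheaves of quiver Hecke algebras}

In this section we construct the sheaves and compute some restrictions. Let
$X_\nu:=\prod_i\operatorname{Sym}^{\nu_i}\PP^1=\prod_i\PP^{\nu_i}$. Each word
$\bi$ of weight $\nu$ gives a finite flat map $\pi_\bi:(\PP^1)^n\to X_\nu$.
Define an $SL_2$-equivariant vector bundle on $X_\nu$ by
$$
\mathcal V(\nu):=\bigoplus_\bi\pi_{\bi*}\cO(\ell_1,\dots,\ell_n),\qquad
\ell_k:=-\sum_{l<k}m_{i_li_k}.
$$
The {\em standard chart} of $\PP^1$ is $\A^1$, with its coordinate $x$ and the
section $v$ of $\cO(1)$ vanishing at $\infty$. The other {\em charts} are its
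translates by $SL_2(\kk)$, with $x'=(ax+b)/u$ and $v'=uv$, where $u=cx+d$. The
divisors supported in a chart form an affine open subset of $X_\nu$, and these
subsets cover $X_\nu$. Over each of them the chart identifies the sections of
$\mathcal V(\nu)$ with $\Pol(\nu)$, so $R(\nu)$ acts. Since
$x_k'-x_l'=(x_k-x_l)/u_ku_l$, a direct calculation shows on overlaps that
\begin{equation}\label{trans}
\tau_k'e(\bi)=
\begin{cases}
\tau_k\,u_k^{\,i_k\cdot i_{k+1}}e(\bi)&\text{if $i_k\ne i_{k+1}$,}\\
u_{k+1}\tau_k\,u_k\,e(\bi)&\text{if $i_k=i_{k+1}$.}
\end{cases}
\end{equation}
Hence the copies of $R(\nu)$ glue to an $SL_2$-stable sheaf of subalgebras
$\cR(\nu)\subseteq\mathcal End(\mathcal V(\nu))$.

Let $G\subset SL_2$ be the product of the diagonal torus and the Frobenius
kernel of the root subgroup $x\mapsto x/(1-tx)$. Representations of $G$ are
graded modules over $H:=\kk[\partial]/(\partial^p)$, with $\deg\partial=2$. We
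have $\deg x=2$, $\deg v=-1$, $\partial x=x^2$ and $\partial v=-xv$.
Differentiating (\ref{trans}) for $u=1-tx$ recovers the formula for
$\partial\tau$ in (\ref{dif}). So $R(\nu)$ is indeed a $p$-DG algebra.

Let $\cS(\nu)$ be the category of $G$-equivariant quasi-coherent
$\cR(\nu)$-modules. Grading shifts are written $X\{d\}$. The sections of
$X\in\cS(\nu)$ over the standard chart form a $p$-DG $R(\nu)$-module. Each
{\em component} $e(\bi)X$ is a sheaf on $(\PP^1)^n$. For $\gamma\in\N[I]$, let
$X\langle\gamma\rangle$ be the twist of $X$ by the line bundle on $X_\nu$ whose
pull-back along $\pi_\bi$ is $\cO(i_1\cdot\gamma,\dots,i_n\cdot\gamma)$.

Let $\add:X_\beta\times X_\gamma\to X_{\beta+\gamma}$ be addition of divisors.
The line bundle of a concatenated word $\bi\bj$ differs from the external
product of those of $\bi$ and $\bj$ by the pull-back of a line bundle on
$X_\gamma$. Therefore the usual embeddings
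$R(\beta)\otimes R(\gamma)\hookrightarrow R(\beta+\gamma)$ glue. We get an
exact functor $\Res_{\beta,\gamma}$, taking values in sheaves on
$X_\beta\times X_\gamma$. It has an exact left adjoint, which defines an
associative product $X\circ Y$.

\begin{lemma}\label{mackey}
For $X\in\cS(\mu)$ and $Y\in\cS(\nu)$, the sheaf
$\Res_{\beta,\gamma}(X\circ Y)$ has a natural filtration whose sections are
indexed by the decompositions $\mu=\mu_1+\mu_2$ and $\nu=\nu_1+\nu_2$ with
$\beta=\mu_1+\nu_1$, in order of increasing $|\mu_2|$. The section is obtained
from $\Res_{\mu_1,\mu_2}X\boxtimes\Res_{\nu_1,\nu_2}Y$ by twisting the factor
$\mu_2$ by $\langle\nu_1\rangle$, then inducing from $(\mu_1,\nu_1)$ and from
$(\mu_2,\nu_2)$.
\end{lemma}

\begin{proof}
On a chart this is the Mackey filtration \cite[Proposition 2.18]{KL1} of the
bimodule representing the functor. The section in question is generated by
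$\tau_w$, where $w$ moves the block $\mu_2$ to the right past the block
$\nu_1$. By (\ref{trans}), $\tau_w'$ equals $\tau_w\prod_ku_k^{i_k\cdot\nu_1}$,
with the product taken over the strands of the block $\mu_2$, plus terms
involving permutations below $w$ in the Bruhat order. These terms lie lower in
the filtration, as $w$ is minimal in its double coset. The product is the
transition function of $\langle\nu_1\rangle$. So the local isomorphisms glue,
and they do so $SL_2$-equivariantly.
\end{proof}

Iterating, the components of $X\circ Y$ are filtered by shuffles of twisted
components of $X$ with {\em untwisted} components of $Y$.

Let $E_i^{(n)}:=\mathcal V(ni)=\pi_*\cO(0,1,\dots,n-1)$ and $E_i:=E_i^{(1)}$.
The nil-Hecke algebra is the full endomorphism algebra of its polynomial
representation over the symmetric polynomials. Hence every $\cR(ni)$-module is
$E_i^{(n)}\otimes\mathcal M$ for a unique sheaf $\mathcal M$ on $\PP^n$.

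\begin{lemma}\label{divided}
We have $\Res_{ai,bi}E_i^{(a+b)}=E_i^{(a)}\boxtimes E_i^{(b)}(a)$ and
$$
(E_i^{(a)}\otimes\mathcal M)\circ(E_i^{(b)}\otimes\mathcal N)\cong
E_i^{(a+b)}\otimes\add_*(\mathcal M(b)\boxtimes\mathcal N).
$$
In particular,
$E_i^{(a)}\circ E_i^{(b)}\cong E_i^{(a+b)}\otimes H^0(\PP^a,\cO(b))$.
\end{lemma}

\begin{proof}
The first statement is clear. By adjunction it gives
$\mathcal Hom(E_i^{(a)}\circ E_i^{(b)},E_i^{(a+b)})=\add_*\cO(0,a)$. The
relative dualizing sheaf of $\add$ is $\cO(b,a)$, so the dual of this bundle is
$\add_*\cO(b,0)$. This proves the second statement for trivial $\mathcal M$ and
$\mathcal N$; for the general case, tensor over $\add_*\cO$. Finally, on a
chart, $H^0(\PP^a,\cO(b))$ is spanned by the Schur polynomials in the first $a$
variables whose partitions have parts $\le b$. These form a basis of
$\add_*\cO$ over the functions on the chart of $\PP^{a+b}$.
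\end{proof}

A {\em monomial} is a product $E_{i_1}^{(n_1)}\circ\cdots\circ E_{i_r}^{(n_r)}$
with all $n_k\ge1$. It is {\em thin} if all $n_k=1$, in which case it is
$\cR(\nu)e(\bi)$. It is {\em big} if $n_r\geq p$. Monomials are coherent,
locally projective and $SL_2$-equivariant. Let $\cT(\nu)$ be the triangulated
subcategory of $D^b(\cS(\nu))$ generated by their grading shifts. It is closed
under tensoring with finite-dimensional graded $H$-modules.

Fix $i\in I$. Set $\sL_mX:=E_i^{(m)}\circ X$ and $\sR_mX:=X\circ E_i^{(m)}$.
For $c\in\Z$, write $\Res_{\nu-mi,mi}X=X'\otimes E_i^{(m)}$, and let
$\sD_m^cX$ be the derived push-forward of $X'(c)$ along $\PP^m$. This is zero if
$m>\nu_i$, and it is $X$ if $m=0$. The functor $\sD_m:=\sD_m^0$ is right
adjoint to $\sR_m$.

\begin{lemma}\label{formulae}
Let $X\in D^b(\cS(\nu))$.
\begin{enumerate}[\rm(a)]
\item If $j\ne i$ then
$\sD_m^c(X\circ E_j^{(n)})\cong\sD_m^{c+n\,i\cdot j}(X)\circ E_j^{(n)}$.
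\item $\sD_m^c\sR_nX$ is naturally an iterated extension of the objects
$$
\sR_{n-k}\sD_{m-k}^{c+2n-k}X\otimes\RG(\PP^k,\cO(c+n-k))
\qquad(0\le k\le m,n).
$$
If $m=n$ and $c=0$, the term with $k=n$ is $X$, and it maps in by the unit of
adjunction.
\item $\sD_m^c\sL_nX$ is naturally an iterated extension of the objects
$$
\sL_{n-k}\sD_{m-k}^{c}X\otimes\RG(\PP^k,\cO(c+i\cdot\nu+n-m))
\qquad(0\le k\le m,n).
$$
\end{enumerate}
Consequently, all of the functors $\sL_m$, $\sR_m$ and $\sD_m^c$ preserve $\cT$.
\end{lemma}

\begin{proof}
Apply Lemmas~\ref{mackey} and~\ref{divided}, letting $k$ be the number of
strands taken from $E_i^{(n)}$. In (b), the $m-k$ strands taken from $X$ are
twisted by $2(n-k)$ in the first lemma and by $k$ in the second. In (c), the
$k$ strands are twisted by $n-k$ on restricting, by $i\cdot\nu-2(m-k)$ on
crossing, and by $m-k$ on inducing. The last assertion follows from (a) and (b)
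by induction on the number of factors in a monomial.
\end{proof}

\section{Composition series}

The aim of this section is to compute $K_0(\cT)$. Let $\cA(\nu)$ be the full
subcategory of $\cS(\nu)$ consisting of the coherent modules that are
{\em constant in the first variable}: each component is pulled back along the
map $(\PP^1)^n\to(\PP^1)^{n-1}$ which forgets the first coordinate. For $\nu=0$
there is no condition.

\begin{lemma}\label{torsionfree}
The category $\cA$ contains the monomials. It is closed under $\circ$, kernels,
cokernels and extensions. The components of any of its objects are torsion-free
and all have the same rank. In particular, its objects have finite length.
\end{lemma}

\begin{proof}
Closure under kernels, cokernels and extensions holds because
$\RG(\PP^1,\cO)=\kk$. The first strand is never twisted in Lemma~\ref{mackey},
so $\cA$ is closed under $\circ$. It contains $E_i^{(n)}$ because $\ell_1=0$.

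Let $X\in\cA(\nu)$. On a chart, and away from the diagonal $x_k=x_{k+1}$, there
is an isomorphism $e(\bi)X\to e(s_k\bi)X$ covering $s_k$. It is $\tau_k$ if
$i_k\neq i_{k+1}$, and $(x_k-x_{k+1})\tau_k-1$ otherwise. So the ranks agree.
Let $W$ be an associated subvariety of $e(\bi)X$. Then $W=\PP^1\times W'$, so
at the generic point of $W$ the first coordinate differs from all of the
others. Using the above isomorphisms, we see that $W'\times\PP^1$ is an
associated subvariety of the component $e(i_2\cdots i_ni_1)X$. Hence the second
coordinate of $W$ is unconstrained too. Repeating the argument gives
$W=(\PP^1)^n$. Thus $X$ is torsion-free, and its length is at most its rank.
\end{proof}

Let $\cW$ be the Serre subcategory of $\cA$ generated by the shifts of
monomials. It is closed under $\circ$. Fix $i\in I$. For $m\ge1$, let $\cW_m$
be the Serre subcategory generated by the shifts of those monomials whose last
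factor is $E_i^{(n)}$ for some $n\ge m$. Set $\cW_0:=\cW$. By
Lemma~\ref{divided}, $\sR_m\cW_k\subseteq\cW_{k+m}$. Write $\sD^c:=\sD_1^c$ and
$\sD:=\sD^0$. Let $\rho X$ be the restriction of $\Res_{\nu-i,i}X$ to the fiber
over the point $0$ of the last $\PP^1$.

\begin{lemma}\label{rho}
\begin{enumerate}[\rm(a)]
\item The functor $\rho:\cA(\nu)\to\cA(\nu-i)$ is exact. If $\nu_i>0$, it kills
no non-zero object.
\item We have $\rho\cW\subseteq\cW$ and $\rho\cW_m\subseteq\cW_{m-1}$ for
$m\geq1$. For $Y\in\cW$, the object $\rho^m\sR_mY$ has a filtration in which one
section is a shift of $Y$ and the others lie in $\cW_1$.
\item For $X\in\cA$, the sheaves $H^0(\sD^cX)$ and $H^1(\sD^cX)$ belong to the
Serre subcategory of $\cA$ generated by the shifts of $\rho X$.
\item On $K_0(\cW)/(q-1)$ we have $\sD^c=\sD+c\rho$ and
$\rho\sD=(\sD+\rho)\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Restriction and push-forward in the last variable preserve constancy in the
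first. So (a) follows from torsion-freeness. By Lemma~\ref{mackey}, and
ignoring shifts, $\rho(Y\circ E_j^{(n)})$ is filtered by
$(\rho Y)\circ E_j^{(n)}$ and, if $j=i$, by $Y\circ E_i^{(n-1)}$. This gives
(b).

The section $xv$ of $\cO(1)$ is killed by $\partial$. It gives an exact
sequence in $\cA$, again up to shifts:
$$
0\to H^0(\sD^{c-1}X)\to H^0(\sD^cX)\to\rho X\to H^1(\sD^{c-1}X)\to
H^1(\sD^cX)\to0.
$$
Here $H^1(\sD^cX)=0$ for $c\gg0$. Also $H^0(\sD^cX)=0$ for $c\ll0$, as this
sheaf is torsion-free and vanishes generically. This proves (c) and the first
formula in (d).

Finally, the last two variables of $\Res_{\nu-2i,2i}X$ carry the pull-back of a
sheaf on $\PP^2$, twisted by $\cO(0,1)$. Interchanging these variables gives
$\sD^a\sD^b\cong\sD^{b+1}\sD^{a-1}$. For $a=b=0$ this says that
$\sD^2=(\sD+\rho)(\sD-\rho)$, which is the second formula.
\end{proof}

\begin{theorem}\label{heart}
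Let $i\in I$ and $m\geq1$.
\begin{enumerate}[\rm(a)]
\item Let $Z$ be a simple object of $\cW_m(\nu)$ that is not in $\cW_{m+1}$.
There is a simple object $Y\in\cW(\nu-mi)$ such that $Z$ occurs exactly once in
a composition series of $Y\circ E_i^{(m)}$, and all of the other composition
factors lie in $\cW_{m+1}$.
\item $\cW_m(\nu)$ is contained in the triangulated category generated by the
shifts of the monomials whose last factor is $E_i^{(n)}$ with $n\geq m$.
\end{enumerate}
Hence $\cT(\nu)$ consists of all bounded complexes with cohomology in
$\cW(\nu)$.
\end{theorem}

\begin{proof}
The last statement follows from (b), since for $\nu\neq0$ each simple object
lies in $\cW_1$ for some $i$; it is clear if $\nu=0$. We use induction on
$|\nu|$. First we establish the following.
\begin{itemize}
\item[$(*)$] If $X\in\cW(\mu)$ with $|\mu|\le|\nu|$ and $\mu_i>0$, and
$\rho X\in\cW_k$ for some $k\ge1$, then $X\in\cW_{k+1}$.
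\end{itemize}
As $\rho$ is exact, we may assume that $X$ is simple. Put $Y:=H^0(\sD X)$. It
lies in $\cW_k$ by Lemma~\ref{rho}(c). If $Y\ne0$, the counit
$Y\circ E_i\to X$ is non-zero, hence surjective, and $(*)$ follows. So suppose
that $Y=0$.

Let $r\geq1$ be minimal such that $\rho^rX\notin\cW_1$. It exists because
$\rho^{\mu_i}X$ is non-zero and has no strands of color $i$. By hypothesis
$r\ge2$. We calculate in the group $\Q\otimes K_0(\cW)/(q-1)$, which has a basis
given by the simple objects up to shift. Let $\equiv$ denote congruence modulo
the span of those in $\cW_1$. By induction, in heights less than $|\nu|$ this
span is generated by classes $[Y'\circ E_i]$. For these we have
$$
\sD[Y'\circ E_i]\equiv[Y']\equiv\rho[Y'\circ E_i].
$$
Applying this to $y:=\rho^{r-1}[X]$ and using Lemma~\ref{rho}(d), we get
$$
\rho^{r-1}\sD[X]=(\sD+(r-1)\rho)\,y\equiv r\,[\rho^rX].
$$
On the right, some simple object outside $\cW_1$ has a positive coefficient.
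But the left hand side is $-[\rho^{r-1}H^1(\sD X)]$, in which no coefficient is
positive. This contradiction proves $(*)$.

Now let $Z$ be as in (a). It is a composition factor of $\sR_mY$ for some
simple $Y\in\cW$, and $Y\notin\cW_1$ since $Z\notin\cW_{m+1}$. By
Lemma~\ref{rho}(a)--(b), exactly one factor $Z'$ in a composition series of
$\sR_mY$ has $\rho^mZ'\notin\cW_1$. All of the others lie in $\cW_{m+1}$, by
$m$ applications of $(*)$. So $Z=Z'$, proving (a).

For (b), use descending induction on $m$. With $Z$ and $Y$ as above, we have
$Y\in\cT$ by the induction on height. So $\sR_mY$ lies in the required
category. So do its composition factors other than $Z$. Hence $Z$ does too.
\end{proof}

We recall from \cite{KL1,KL2,R2} that the split Grothendieck ring of finitely
generated projective graded modules over the algebras $R(\nu)$ is $\f$, with
$\theta_i^{(n)}$ corresponding to the sections of $E_i^{(n)}$ over the standard
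chart. So restricting to this chart and forgetting $\partial$ defines a
surjective algebra homomorphism
$$
\kappa:\bigoplus_\nu K_0(\cT(\nu))\to\f.
$$

\begin{theorem}\label{generic}
The map $\kappa$ is an isomorphism. An object $X\in\cW$ lies in $\cW_m$
whenever $\kappa[X]\in\Q(q)\,\f\,\theta_i^m$.
\end{theorem}

\begin{proof}
By Theorem~\ref{heart}, $K_0(\cT)=K_0(\cW)$. So it is a free
$\Z[q,q^{-1}]$-module, and it is spanned by the monomials. By
Lemma~\ref{divided}, over $\Q(q)$ it is generated as an algebra by the $[E_i]$.
The algebra $\Q(q)\otimes\f$ is defined by the quantum Serre relations
\cite[Theorem 33.1.3]{L}. So it suffices to show that $\kappa$ is injective in
weight $\nu=(d+1)i+j$, where $j\ne i$ and $d=-i\cdot j$.

The sheaf $Z=E_i^{(d+1)}\circ E_j$ has rank one, so it is simple.
Lemma~\ref{formulae}(a) and Lemma~\ref{divided} give
$\sD Z\cong E_i^{(d)}\circ E_j$. Thus the counit $\sD Z\circ E_i\to Z$ is
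surjective, and $Z\in\cW_1$. It follows that $\cW(\nu)=\cW_1(\nu)$. By
Theorem~\ref{heart}(b), $K_0(\cW(\nu))$ is spanned by the classes of
$E_i^{(a)}\circ E_j\circ E_i^{(d+1-a)}$ for $0\le a\le d$. Their images in $\f$
are linearly independent, as required.

For the last statement, $[X]$ lies in the $\Q(q)$-span of the simple objects of
$\cW_m$. Hence every composition factor of $X$ is in $\cW_m$.
\end{proof}

\section{The positive half}

Now we pass to $p$-DG modules. Let $A$ be a $p$-DG algebra whose graded pieces
are finite-dimensional and vanish in sufficiently negative degrees. Let
$\cE(A)$ be the category of $p$-DG modules that are finitely generated and
projective over $A$. This is a Krull-Schmidt Frobenius category, whose
projective objects are the contractible modules. Its stable category
$\underline\cE(A)$ is a full subcategory of the homotopy category. The thick
subcategory of $\underline\cE(A)$ generated by the shifts of $A$ maps
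equivalently onto $D^c(A)$; see \cite[Corollary 7.15]{Q}. Write $K_0(A)$ for the
split Grothendieck group of finitely generated projective graded $A$-modules,
with no differential.

\begin{lemma}\label{character}
Suppose that $\partial$ is the coefficient of $t$ in a graded algebra
homomorphism $\varphi:A\to A[[t]]$ which is the identity modulo $t$, where
$\deg t=-2$. Then forgetting $\partial$ induces a homomorphism
$$
\chi:K_0(\underline\cE(A))\to\OO\otimes K_0(A).
$$
\end{lemma}

\begin{proof}
Let $J$ be the graded radical of $A$. For large $N$, the ideal $J_N$ generated
by the elements of degree $\ge N$ lies in positive degrees. So
$J_N\subseteq J$, the algebra $A/J_N$ is finite-dimensional, and $J/J_N$ is
nilpotent. The map $\varphi$ induces $\bar\varphi:A\to(A/J)[t]$. This kills
$J_N$ for large $N$, and its image spans $(A/J)[t]$ over $\kk[t]$. Hence
$\bar\varphi(J)$ spans a nilpotent ideal of $(A/J)[t]$, which must be zero. In
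particular $\partial J\subseteq J$.

For each simple graded module $L$, it follows that $\partial$ acts on the block
$\End_\kk(L)$ of $A/J$ as the commutator with an element $z$ of degree $2$. The
element $z^p$ is central and nilpotent, so it is zero. Thus $L$ is a $p$-DG
module. If $Q\in\cE(A)$ is contractible, then the graded space of homomorphisms
from $Q$ to $L$ is a finite-dimensional free $H$-module. So every multiplicity
in the decomposition of $Q$ into indecomposable projectives is divisible by
$\Psi$.
\end{proof}

The lemma applies to $R(\nu)$: take $\varphi(x)=x/(1-tx)$ and use (\ref{trans})
with $u=1-tx$. Restriction to the standard chart sends $\cT(\nu)$ to
$D^b(\cE(R(\nu)))$. For any Frobenius category, the inclusion of $\cE$ into
$\underline\cE$ extends to an exact functor $D^b(\cE)\to\underline\cE$; see
\cite{KV}. So we have exact functors
$$
\cT(\nu)\to\underline\cE(R(\nu))\to D(R(\nu)),
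$$
where the last category is the $p$-DG derived category. Call the composite
$\Phi$. Both functors kill $X\otimes H$ for every $X$.

Theorem~\ref{generic} and Lemma~\ref{character} already give a categorification
of the divided power algebra: {\em the triangulated subcategories of the
$\underline\cE(R(\nu))$ generated by the shifts of monomials have Grothendieck
ring $\OO\otimes\f$.} Indeed, $\OO\otimes K_0(\cT)=\OO\otimes\f$ surjects onto
this ring, and $\chi$ is a left inverse. To reach $\bu^+$ we need one more
step. It is the only place where we use the assumption that
$p>m_{ij}+m_{ji}$. Let $\mathbf J\subseteq\OO\otimes\f$ be the left ideal
generated by all $\theta_i^{(n)}$ with $n\geq p$.

\begin{lemma}\label{straighten}
The thin monomials and the big monomials, with their shifts, generate $\cT$ as
a thick subcategory. Also $\OO\otimes\f=\bu^++\mathbf J$.
\end{lemma}

\begin{proof}
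Let $\mathcal G$ be the thick subcategory that they generate. It is stable
under $E_i\circ-$. For $n<p$ we have $E_i^{\circ n}\cong E_i^{(n)}\otimes W$,
where $\dim W=n!$ is invertible in $\kk$. So $E_i^{(n)}$ is a summand of
$E_i^{\circ n}\otimes W^*$, and $\mathcal G$ is stable under
$E_i^{(n)}\circ-$.

Next we show that $E_i^{(n)}\circ M\in\mathcal G$ for all $i$, all $n$ and all
thin $M$, by induction on the length of $M$. We may assume that $n\ge p$ and
$M=E_j\circ M'$. If $j=i$, apply Lemma~\ref{divided}. Otherwise put
$d=-i\cdot j<p$. The Serre relations give
$\theta_i^{(n)}\theta_j\in\Q(q)\f\theta_i^{n-d}$, so
$E_i^{(n)}\circ E_j\in\cW_{n-d}$ by Theorem~\ref{generic}. By
Theorem~\ref{heart}(b), $E_i^{(n)}\circ M$ lies in the triangulated category
generated by the shifts of
$$
E_i^{(a)}\circ E_j\circ\big(E_i^{(n-a)}\circ M'\big)\qquad(0\le a\le d).
$$
These belong to $\mathcal G$ by induction, since $a<p$.

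Left multiplication preserves big monomials. So $\mathcal G$ is stable under
every $E_i^{(n)}\circ-$, and therefore contains all monomials. The same
argument in the Grothendieck ring proves the second statement, using that
$[n]!$ is a unit of $\OO$ for $n<p$.
\end{proof}

\begin{theorem}\label{half}
The functor $\Phi$ takes values in $D^c(R(\nu))$. It induces an $\OO$-linear map
$$
\iota:\OO\otimes\f\to\bigoplus_\nu K_0(D^c(R(\nu))),
$$
which kills $\mathbf J$ and restricts to an algebra isomorphism
$\bu^+\cong\bigoplus_\nu K_0(\cF(R(\nu)))$. Moreover
$\OO\otimes\f=\bu^+\oplus\mathbf J$.
\end{theorem}

\begin{proof}
On the standard chart, $\cO(p-1)$ has a generator $w$ with
$\partial(x^kw)=(k+1)x^{k+1}w$. So its sections form a free $H$-module. By the
remark after Lemma~\ref{mackey}, each component of a big monomial is filtered
by external products having $\cO(p-1)$ as one factor. Hence $\Phi$ kills big
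monomials. It sends thin monomials to the modules $R(\nu)e(\bi)$. By
Lemma~\ref{straighten}, it takes values in $D^c$.

Theorem~\ref{generic} now defines $\iota$, and $\iota(\mathbf J)=0$. The image
$\iota(\bu^+)$ is spanned by the classes $[R(\nu)e(\bi)]$, so it is
$K_0(\cF)$ by \cite{T}. The restriction of $\iota$ to $\bu^+$ is multiplicative,
and the restriction of $\chi\iota$ is the inclusion of $\bu^+$. So $\iota$ is
injective on $\bu^+$, and $\bu^+\cap\mathbf J=0$.
\end{proof}

\section{The whole \texorpdfstring{$2$}{2}-category}

In this section we deduce the second isomorphism in the Main Theorem. Set
$$
\sigma:=(F_iE_j\eps)\circ(F_i\tau F_i)\circ(\eta E_jF_i):
E_jF_i1_\la\to F_iE_j1_\la.
$$
The $2$-morphisms which are inverted in the definition of $\U$ are
\begin{align}
\sigma&:E_jF_i1_\la\to F_iE_j1_\la&&(i\ne j),\label{inv1}\\
(\sigma,\eps,\eps x,\dots,\eps x^{\la_i-1})^T&:E_iF_i1_\la\to
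F_iE_i1_\la\oplus1_\la^{\oplus\la_i}&&(\la_i\ge0),\label{inv2}\\
(\sigma,\eta,x\eta,\dots,x^{-\la_i-1}\eta)&:E_iF_i1_\la\oplus
1_\la^{\oplus-\la_i}\to F_iE_i1_\la&&(\la_i\le0).\label{inv3}
\end{align}
We need two known facts, which apply to this presentation thanks to \cite{B}.
The spaces of $2$-morphisms are finite-dimensional in each degree and are zero
in sufficiently negative degrees \cite{KL3}. The split Grothendieck ring of the
idempotent completion of $\U$ is $\dot{\mathbf U}$; this follows from
\cite{KL3} and Webster's non-degeneracy theorem \cite{W}.

\begin{lemma}\label{flow}
The derivation $\partial$ of $\U$ is well defined and satisfies $\partial^p=0$.
Forgetting it induces an algebra homomorphism
$\chi:K_0(D^c(\U))\to\OO\otimes\dot{\mathbf U}$.
\end{lemma}

\begin{proof}
Define $\varphi:\U\to\U[[t]]$ on $x$ and $\tau$ as we did for $R(\nu)$, and put
$$
\varphi(\eta):=(1-tx)^{-1-\la_i}\eta,\qquad
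\varphi(\eps):=\eps(1-tx)^{\la_i-1}.
$$
The quiver Hecke relations are preserved by (\ref{trans}). In each adjunction
relation, the outer weights of the cup and the cap are $\mu$ and
$\mu+\alpha_i$ for some $\mu$, so the two powers of $1-tx$ cancel. The images
of (\ref{inv1})--(\ref{inv3}) are invertible, since their constant terms are.
So $\varphi$ is well defined, and its linear term is $\partial$. The derivation
$\partial^p$ vanishes on $x,\tau,\eta$ and $\eps$, hence also on the adjoined
inverses. Now apply Lemma~\ref{character} to the endomorphism algebras of
finite direct sums of $1$-morphisms.
\end{proof}

For a word $\bi$, let $E_\bi:=E_{i_1}\cdots E_{i_n}$, and let
$F_\bi:=F_{i_n}\cdots F_{i_1}$ be its right adjoint. The natural homomorphism
from $R(\nu)$ to the endomorphisms of $\bigoplus_\bi E_\bi1_\la$ commutes with
$\partial$. For $F$ we have the following counterpart.

\begin{lemma}\label{mates}
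There is a homomorphism of $p$-DG algebras from $R(\nu)$ to the endomorphism
algebra of $\bigoplus_\bi1_\la F_\bi$ which sends $e(\bi)$ to the identity of
$1_\la F_\bi$.
\end{lemma}

\begin{proof}
Taking right mates gives an anti-homomorphism $r\mapsto r^\vee$. By
(\ref{dif}), the nested cups and caps used to define it satisfy
$\partial\eta_\bi=y\eta_\bi$ and $\partial\eps_\bi=-\eps_\bi y$, where
$$
y:=\sum_{\bi}\sum_k\big(1+\la_{i_k}+i_k\cdot(i_{k+1}+\cdots+i_n)\big)x_ke(\bi).
$$
Hence $\partial(r^\vee)=(\partial r+ry-yr)^\vee$. Let $\psi$ be the
anti-automorphism of $R(\nu)$ fixing the generators. We claim that
$\partial r+ry-yr=\psi\partial\psi(r)$. Both sides are derivations, and they
agree on $e(\bi)$ and $x_k$. On a crossing $\tau:E_iE_j\to E_jE_i$ both give
$-\delta_{ij}-(i\cdot j)\tau x_2$. So $r\mapsto\psi(r)^\vee$ is the desired
homomorphism.
\end{proof}

For $\mathfrak{sl}_2$, the filtrations in the next proof appear in \cite{EQ1}.

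\begin{lemma}\label{commutator}
In $K_0(\cF(\U))$ we have
$[E_jF_i1_\la]-[F_iE_j1_\la]=\delta_{ij}[\la_i][1_\la]$.
\end{lemma}

\begin{proof}
The three factors of $\sigma$ contribute to $\partial\sigma$ the result of
replacing $\tau$ by
$$
(\la_i-1+i\cdot j)\,\tau x_1+\big(\delta_{ij}-(i\cdot j)\tau x_1\big)
+(1-\la_i)\,x_2\tau.
$$
Since $\tau x_1-x_2\tau=\delta_{ij}$, this equals $\delta_{ij}\la_i$. Thus
$$
\partial\sigma=\delta_{ij}\la_i\,\eta\eps,\quad
\partial(\eps x^n)=(n+1-\la_i)\eps x^{n+1},\quad
\partial(x^n\eta)=(n+1+\la_i)x^{n+1}\eta.
$$
So (\ref{inv1}) is an isomorphism killed by $\partial$. In (\ref{inv2}) and
(\ref{inv3}), the derivative of each entry factors through the next entry, and
the last entry is killed by $\partial$. Therefore these isomorphisms transport
the differential on a representable module to a triangular one, whose diagonal
entries are the differentials of the summands. This gives a filtration by
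$p$-DG submodules with the summands as its sections. The degrees of the entries
other than $\sigma$ are $1-|\la_i|,3-|\la_i|,\dots,|\la_i|-1$, and the relation
follows.
\end{proof}

\begin{theorem}
The map $\chi$ restricts to an isomorphism $K_0(\cF(\U))\cong\dot\bu$.
\end{theorem}

\begin{proof}
Its image is spanned by the products of Chevalley generators, so it is
$\dot\bu$. By Theorem~\ref{half} and Lemma~\ref{mates}, and because $\bu^+$ is
stable under reversing words, there is a well-defined map
$$
\bu^+\otimes_{\OO}\bu^+\to K_0(\cF(\U))1_\la,\qquad
\theta_{j_1}\cdots\theta_{j_r}\otimes\theta_{i_1}\cdots\theta_{i_n}\mapsto
[F_{j_1}\cdots F_{j_r}E_{i_1}\cdots E_{i_n}1_\la].
$$
It is surjective by Lemma~\ref{commutator}. Its composite with $\chi$ is a
restriction of the triangular decomposition
$\f\otimes\f\cong\dot{\mathbf U}1_\la$ of \cite[\S23.2]{L}, specialized to
$\OO$. This composite is injective because $\bu^+$ is a direct summand of
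$\OO\otimes\f$. Hence $\chi$ is injective on $K_0(\cF(\U))$.
\end{proof}

The Main Theorem is now proved.

\section{Direct summands}

It remains to prove Theorem~\ref{summands}. Let $\cP(\nu)$ be the thick
subcategory of $\cT(\nu)$ generated by the objects $X\otimes H$. Let $\cC(\nu)$
be the idempotent completion \cite{BS} of $\cT(\nu)/\cP(\nu)$. The functors
$\sL_m,\sR_m,\sD_m^c$ and $\Phi$ pass to $\cC$, as do the adjunctions and the
natural triangles of Lemma~\ref{formulae}. Call $\nu$ {\em good} if
$K_0(\cC(\nu))$ is spanned over $\OO$ by the monomials.

Let $\uH$ be the stable category of graded $H$-modules; bounded complexes of
$H$-modules define objects in it. For $X,Y\in\cT(\nu)$, we regard
$\RHom(X,Y):=\RHom_{\cR(\nu)}(X,Y)$ as such a complex. Its cohomology groups
$\Ext^k(X,Y)$ are finite-dimensional.

\begin{lemma}\label{tate}
We have $\Hom_{\cC}(X,Y)=\Hom_{\uH}(\kk,\RHom(X,Y))$ for $X,Y\in\cT(\nu)$. If
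$\nu$ is good then $\cF(R(\nu))=D^c(R(\nu))$.
\end{lemma}

\begin{proof}
Let $\Omega^r$ be the $r$th syzygy of the $H$-module $\kk$. The maps
$Y\to Y\otimes\Omega^r[r]$ have cones in $\cP$. For a monomial $M$, morphisms
in $\cT$ out of $M\otimes H$ are computed by the groups $\Ext^k(M,-)$, which
vanish on sheaves for $k>|\nu|$. Hence for any $Z\in\cP$ we have
$\Hom_\cT(Z,Y\otimes\Omega^r[r])=0$ when $r\gg0$. It follows that
$$
\Hom_\cC(X,Y)=\varinjlim_r\Hom_\cT(X,Y\otimes\Omega^r[r]),
$$
which is the first assertion.

Take $X=\cR(\nu)e(\bi)$ and a thin monomial $Y$. Then $\Phi$ acts on morphisms
from $X$ to the shifts of $Y$ through the restriction map
$\RG((\PP^1)^n,e(\bi)Y)\to\Gamma(\A^n,e(\bi)Y)$. We claim that this is an
isomorphism in $\uH$. As $e(\bi)Y$ is filtered by line bundles, it is enough to
treat $\cO(\ell)$ on $\PP^1$. There the cone has the basis $x^kv^\ell$ for
$k>\ell$, with $\partial(x^kv^\ell)=(k-\ell)x^{k+1}v^\ell$, and this is a free
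$H$-module. So $\Phi$ identifies the thick subcategory of $\cC(\nu)$ generated
by the shifts of thin monomials with $D^c(R(\nu))$. In particular,
$K_0(\cC(\nu))\to K_0(D^c(R(\nu)))$ is onto. If $\nu$ is good, then
Theorem~\ref{half} gives $K_0(D^c)=\iota(\OO\otimes\f_\nu)=K_0(\cF)$. Now apply
\cite{T}.
\end{proof}

\begin{lemma}\label{weights}
Let $n=|\nu|\geq1$. The simple objects of $\cW(\nu)$ are the shifts of certain
$SL_2$-equivariant sheaves $X_b$, which satisfy
$\Ext^0(X_b,X_c)=\delta_{bc}\kk$. The weights of the $SL_2$-modules
$\Ext^k(X_b,X_c)$ are at most $a_{\max}n^4-2$.
\end{lemma}

\begin{proof}
Suppose that $X$ and $X'$ are simple in $\cW$ and $SL_2$-equivariant. If the
$SL_2$-module $\Ext^0(X,X')$ is non-zero, its highest weight $d$ is
non-negative. An element of this weight is killed by $\partial$, so it is an
isomorphism $X\{d\}\cong X'$. By symmetry $d=0$. So $\Ext^0(X,X')$ is $\kk$ or
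zero.

We construct the equivariant structures by the double induction used in
Theorem~\ref{heart}. With the notation there, $X:=Y\circ E_i^{(m)}$ is
equivariant, and so are the simple objects $X_c$ of $\cW_{m+1}$. Repeatedly
replace $X$ by the cokernel of a non-zero evaluation map
$X_c\otimes\Ext^0(X_c,X)\to X$, or by the kernel of a non-zero coevaluation map
$X\to X_c\otimes\Ext^0(X,X_c)^*$. This ends with an equivariant subquotient
having no non-zero subobject or quotient in $\cW_{m+1}$. By
Theorem~\ref{heart}(a), it is the simple object $Z$.

The evaluation maps are injective, since $\Ext^0(X_c,X_c)=\kk$. So any
$SL_2$-equivariant object of $\cW$ is filtered by objects $X_c\otimes W$ for
$SL_2$-modules $W$. In particular, if $X_c\{d\}$ is one of its composition
factors then so is $X_c\{-d\}$.

Put $C:=a_{\max}\binom n2$. By Lemma~\ref{mackey}, the components of thin
monomials of height $\le n$ are filtered by line bundles $\cO(c_1,c_2,\dots)$
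with $\sum|c_k|\le C$. Any monomial becomes thin after tensoring with a
suitable non-zero $SL_2$-module. Hence, for monomials $M$ and $M'$, all weights
of $\Ext^*(M,M')$ lie in $[-C,C]$, and so do all weights in the fibers of the
components of $M$ at the origin. Taking these fibers is exact and faithful on
$\cW$, by Lemma~\ref{rho}(a). The sheaves $(Y\circ E_i^{(m)})\{\pm d'\}$ are
both subquotients of a monomial for some $d'$, so the same bound holds for the
fibers of $Y\circ E_i^{(m)}$. By the previous paragraph, each composition
factor $X_c\{d\}$ of this sheaf has $|d|\le C$.

The double induction has depth at most $n^2$. Therefore $X_b$ lies in the
triangulated category generated by the $M\{d\}$ for monomials $M$ and
$|d|\le n^2C$. So the weights of $\Ext^*(X_b,X_c)$ are at most
$(2n^2+1)C\le a_{\max}n^4-2$.
\end{proof}

\begin{lemma}\label{largep}
If $p\ge a_{\max}|\nu|^4$ then $\nu$ is good.
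\end{lemma}

\begin{proof}
The case $\nu=0$ is the fact that $K_0(D^c(\kk))=\OO$; assume that $\nu\ne0$.
Let $V_r$ be the indecomposable $H$-module of dimension $r+1$ centered in degree
$0$. The finite-dimensional indecomposable objects of $\uH$ are the $V_r\{d\}$
for $0\le r\le p-2$ and $d\in\Z$. We have $V_r\{d\}[1]\cong V_{p-2-r}\{d-p\}$,
and $V_r\otimes V_s$ is a sum of unshifted modules $V_l$; see
\cite[\S2.1]{KQ}. A non-zero map $V_r\{d\}\to V_s\{d'\}$ exists only if
$d'\le d$. So the sums of modules $V_r\{d\}$ with $0\le d<p$ form the heart
$\mathcal H$ of a bounded $t$-structure on the finite-dimensional objects of
$\uH$. This heart has finite length, and it is stable under tensoring with each
$V_s$.

By Lemma~\ref{weights}, the composition factors of the $SL_2$-modules
$\Ext^k(X_b,X_c)$ have highest weight $\le p-2$. They restrict to the
$H$-modules $V_s$. So tensoring with $\Ext^k(X_b,X_c)$ preserves $\mathcal H$.
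For simple objects $S,S'$ of $\mathcal H$ and $l\le0$, the groups $\Ext^k$ with
$k\ge1$ therefore make no contribution in Lemma~\ref{tate}, and we get
$$
\Hom_\cC(X_b\otimes S,X_c\otimes S'[l])=\delta_{bc}\Hom_{\uH}(S,S'[l]).
$$
Thus the objects $X_b\otimes S$ are pairwise orthogonal, their endomorphism
rings are division rings, and they have no extensions of negative degree. They
generate $\cT(\nu)/\cP(\nu)$ as a triangulated category. So they are the simple
objects in the heart of a bounded $t$-structure \cite{AN}. A category with a
bounded $t$-structure is idempotent complete \cite{LC}. Hence
$\cC(\nu)=\cT(\nu)/\cP(\nu)$, and $\nu$ is good.
\end{proof}

Weights outside the fundamental chamber can be reduced to smaller ones for any
$p$. Fix $i\in I$. For $m\ge1$, let $\cC_m$ be the thick subcategory of $\cC$
generated by the images of the functors $\sR_n$ with $n\ge m$.
Lemmas~\ref{divided} and~\ref{formulae}(b) imply that
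\begin{equation}\label{filt}
\sR_m\cC_1\subseteq\cC_{m+1},\qquad
\sD_m\cC_{m+1}\subseteq\cC_1,\qquad
\sD_m^{-1}\cC_1\subseteq\cC_1.
\end{equation}
For the last inclusion, note that $\RG(\PP^n,\cO(-1))=0$ when $n\geq1$. They
also imply that the cone of the unit $Y\to\sD_m\sR_mY$ lies in $\cC_1$.

\begin{lemma}\label{sod}
Each $X\in\cC(\nu)$ admits a morphism $X\to\pi_mX$ whose cone is in $\cC_m$ and
whose target is in the right orthogonal $\cC_m^\perp$. On $K_0(\cC(\nu))$ we
have
$$
\pi_m=\pi_{m+1}-\pi_{m+1}\sR_m\sD_m\pi_{m+1}.
$$
\end{lemma}

\begin{proof}
For $m>\nu_i$, take $\pi_m$ to be the identity. Then use descending induction
on $m$. Let $Z:=\pi_{m+1}X$ and $Y:=\sD_mZ$. By adjunction and (\ref{filt}),
$\sD_m$ maps $\cC_{m+1}^\perp$ into $\cC_1^\perp$. The counit $\sR_mY\to Z$
factors through $Z':=\pi_{m+1}\sR_mY$, which lies in
$\cC_m\cap\cC_{m+1}^\perp$. The resulting composite
$$
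Y\to\sD_m\sR_mY\to\sD_mZ'\to\sD_mZ=Y
$$
is the identity. The cones of the first two maps lie in $\cC_1$, while $Y$ and
$\sD_mZ'$ lie in $\cC_1^\perp$. So $Y\to\sD_mZ'$ is an isomorphism, hence so is
$\sD_mZ'\to\sD_mZ$. The cone of $Z'\to Z$ is therefore killed by $\sD_m$. It
also lies in $\cC_{m+1}^\perp$, so it lies in $\cC_m^\perp$. We take it to be
$\pi_mX$.
\end{proof}

\begin{lemma}\label{reduce}
Suppose that $h:=i\cdot\nu>0$ and that $\nu-ki$ is good for $1\le k\le\nu_i$.
Then $\nu$ is good.
\end{lemma}

\begin{proof}
Let $\Sigma\subseteq\bigoplus_\mu K_0(\cC(\mu))$ be the span of the monomials.
It is stable under $\sL_m$, $\sR_m$ and $\sD_m^c$, hence also under $\pi_m$ by
Lemma~\ref{sod}. Take $z\in K_0(\cC(\nu))$. By hypothesis,
$\sD_m^cz'\in\Sigma$ for all $m\geq1$ and all $z'\in K_0(\cC(\nu))$. So
Lemma~\ref{sod} shows that $z-\pi_1z\in\Sigma$. It remains to deal with
$\pi_1z$.

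For $n\gg0$, the Serre relations give
$\theta_i^{(n)}\f_\nu\subseteq\Q(q)\f\theta_i$. By Theorems~\ref{generic}
and~\ref{heart}, $\sL_n$ then maps every monomial of weight $\nu$ into $\cC_1$.
Hence it maps all of $\cC(\nu)$ into $\cC_1$. Using (\ref{filt}), we deduce that
$\pi_1\sD_n^{-1}\sL_nz=0$. On the other hand, Lemma~\ref{formulae}(c) expresses
$\sD_n^{-1}\sL_nz$ as $z$ times the class of $\RG(\PP^n,\cO(h-1))$, plus
multiples of the elements $\sL_k\sD_k^{-1}z$ with $k\geq1$. These elements lie
in $\Sigma$. Thus
$$
\qbinom{n+h-1}{h-1}\pi_1z\in\Sigma\qquad\text{for all $n\gg0$.}
$$
By the identity
$\qbinom{a+1}{b}-q^b\qbinom ab=q^{b-a-1}\qbinom a{b-1}$ and induction on $b$,
the elements $\qbinom ab$ for fixed $b\geq0$ and all sufficiently large $a$
generate the unit ideal of $\Z[q,q^{-1}]$. So $\pi_1z\in\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{summands}]
The hypothesis passes from $\nu$ to all smaller weights. We show by induction
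on $|\nu|$ that $\nu$ is good. If $i\cdot\nu>0$ for some $i$, this is
Lemma~\ref{reduce}. Otherwise it is Lemma~\ref{largep}. Now apply
Lemma~\ref{tate} and Theorem~\ref{half}.
\end{proof}

\end{document}
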